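# Exchange markets with spending constraints: a rational convex program and a faster strongly polynomial algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Devanur, Garg and Végh gave a rational convex program for linear Arrow–Debreu markets that is feasible exactly when an equilibrium exists. We extend their theorem to spending constraint utilities and solve the extended program exactly in strongly polynomial time. Only a weakly polynomial exact algorithm was known for these markets. For linear markets with $n$ agents and $m$ nonzero utilities, our algorithm uses $O(mn^3\log^2 n)\le O(n^5\log^2 n)$ arithmetic operations. The previous strongly polynomial bound, due to Garg and Végh, was $O(n^{10}\log^2 n)$.

## 1. Introduction

### 1.1 The model

There are $n$ traders, and trader $i$ owns one unit of good $i$. Preferences are given by a directed multigraph with $m$ arcs, called *segments*. Loops are allowed, and $E_i$ is the set of segments with tail $i$. A segment $e=(i,j)$ lets trader $i$ spend up to a fraction $B_e>0$ of her income on good $j$, at utility $u_e>0$ per unit of the good. Her feasible *share vectors* form the set
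$$Z_i=\Big\{z_i\in\mathbb R^{E_i}:\ 0\le z_e\le B_e,\ \sum_{e\in E_i}z_e=1\Big\}.$$
We assume $Z_i\neq\emptyset$, so $m\ge n$. A segment is *used* if $z_e>0$ and *full* if $z_e=B_e$.

At prices $p>0$, the *cost* of $e=(i,j)$ is $p_j/u_e$. A vector $z_i\in Z_i$ maximizes utility if and only if no used segment of $i$ costs more than a non-full one. We then call $z_i$ *optimal*. The *surplus* of good $j$ is
$$s_j=p_j-\sum_{e=(i,j)}p_iz_e .$$
Surpluses always sum to zero. An *equilibrium* consists of positive prices and optimal shares with $s=0$.

This is the spending constraint exchange model of Devanur and Vazirani [7], with caps as in [1]. A cap $B_e\ge1$ is vacuous, and we replace it by $B_e=2$. *Linear* markets are those in which all caps are vacuous. A trader is *forced* if her caps sum to exactly 1. Let $\kappa\le m$ be the number of segments with $B_e<1$ whose trader is not forced.

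**Arbitrary endowments** are included. Suppose agent $a$ owns a fraction $w_{ag}$ of good $g$, and every agent owns something. Create a node for each agent and each good, and keep the agents' segments. For each $w_{ag}>0$, add a segment $(g,a)$ with cap $w_{ag}$ and utility 1. Node $g$ has only one feasible share vector, and zero surplus at node $a$ says that $p_a$ is the income of $a$. The added segments do not contribute to $\kappa$.

### 1.2 Previous results

**Linear markets.** Devanur, Garg and Végh [6] gave a convex program with linear constraints. It is feasible exactly under Gale's existence condition [10], its optimal solutions are the equilibria, and it has a rational optimum of polynomial size.

Weakly polynomial algorithms are due to Jain [13], Ye [18], and Duan and Mehlhorn [9]. For integer utilities at most $u_{\max}$, Duan, Garg and Mehlhorn [8] gave a combinatorial $O(n^7\log^3(nu_{\max}))$ algorithm, extended to arbitrary endowments in [3]. Jiang, Lee, Song and Wong [14] state an $O(mn^2\log(nu_{\max}))$ bound using cutting planes. The best strongly polynomial bound I know of is $O(n^{10}\log^2n)$, by Garg and Végh [11], for markets with one good per agent.

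**Spending constraints.** For the special case of Fisher markets, there is a convex program by Birnbaum, Devanur and Xiao [2] and a strongly polynomial algorithm by Végh [17]. For exchange markets, [7] gave an approximation scheme. Bei, Garg and Hoefer [1] gave a weakly polynomial algorithm that finds an exact rational equilibrium under a sufficient condition for existence.

### 1.3 New results

Define
$$G_i(p)=\max_{z_i\in Z_i}\ \sum_{e=(i,j)\in E_i}z_e\,p_i\log\frac{u_ep_i}{p_j},$$
and consider the program
$$
\begin{aligned}
\min\ \ &\sum_iG_i(p)-\sum_e y_e\log u_e\\
\text{s.t.}\ \ &\sum_{e\in E_j}y_e=p_j=\sum_{e=(i,j)}y_e,\quad p_j\ge1 &&\text{for all }j,\\
&0\le y_e\le B_ep_i&&\text{for all }e=(i,j).
\end{aligned}\tag{CP}
$$
For linear markets, $G_i(p)=p_i\log(p_i/\beta_i)$ with $\beta_i=\min_jp_j/u_{ij}$. In that case (CP) is the program of [6] with $\beta$ eliminated. The existence condition of [6] generalizes as follows.

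> $(\star)$ For every trader, the caps of her segments into her own strongly connected component sum to at least 1.

**Theorem 1.** (CP) is a convex program. It is feasible if and only if $(\star)$ holds, and if and only if an equilibrium exists. In that case its value is 0, and its optimal solutions are exactly the equilibria with $p\ge1$, where $y_e=p_iz_e$. The optimal set is a polyhedron. For rational data, its vertices are rational and of polynomial size.

**Theorem 2 (main result).** A deterministic strongly polynomial algorithm finds an exact equilibrium, or reports that none exists, using
$$O\big((n+\kappa)\,mn^2\log^2m\big)$$
arithmetic operations and comparisons.

Strong polynomiality includes the requirement that all numbers computed have size polynomial in the input size. To my knowledge, this is the first strongly polynomial algorithm for spending constraint exchange markets.

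For linear markets $\kappa=0$, and the bound is $O(mn^3\log^2n)$. This improves on [11] by a factor of at least $n^5$. The same bound holds for linear markets with arbitrary endowments, where $n$ counts agents and goods and $m$ counts nonzero utilities and endowments. It also improves on the combinatorial weakly polynomial bounds [3, 8]. It does not improve on [14] when the utilities are small integers.

**Method and credit.** The outer framework is that of Garg and Végh [11], which builds on Orlin [16] and Végh [17]. It reveals constraints from large flows and restarts from the largest solution of a two-variable system that approximates the market equations. Adjusting prices across gaps in the sorted surpluses, with a quadratic potential, goes back to [5, 9, 1]. The new ingredients are:

- a descending-price sweep that treats all gaps in near-linear total time (Section 3);
- a sparse two-variable system that accommodates income-dependent caps (Section 5);
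- a progress argument that needs only one price, rather than the geometric mean of all prices, to grow by a polynomial factor (Section 6).

Besides textbook algorithms for shortest paths, maximum flow and Gaussian elimination, we use one cited result.

**Fact A** (Hochbaum and Naor [12]; used in this form in [11]; see also [4, 15]). Consider a nonempty bounded polyhedron in $O(n)$ variables, defined by $O(m)$ inequalities that each have at most one positive and at most one negative coefficient. It has a coordinatewise greatest point, which can be computed in strongly polynomial time with $O(mn^2\log m)$ operations.

## 2. Preliminaries

A vector $z_i\in Z_i$ is optimal if and only if there is a threshold $\beta_i>0$ such that every $e=(i,j)\in E_i$ satisfies
$$z_e>0\Rightarrow p_j\le u_e\beta_i,\qquad z_e<B_e\Rightarrow p_j\ge u_e\beta_i. \tag{O}$$
A *state* is a triple $(p,z,\beta)$ with $p,\beta>0$ and $z_i\in Z_i$ that satisfies (O). Scaling $(p,\beta)$ gives another state and scales $s$ by the same factor. For a set $T$ of goods, let $s(T)=\sum_{j\in T}s_j$, and let $z_i(T)$ be the total share of $i$ on segments with head in $T$.

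**Reduction to strongly connected markets.** Suppose $(\star)$ holds. Each strongly connected component, with its internal segments, is then a market. Given an equilibrium of each, put $z_e=0$ on the segments between components. In topological order, scale each component so that $p_j\ge u_e\beta_i$ on all segments entering it. The result satisfies (O) and is an equilibrium.

This reduction preserves polynomial sizes. It does not increase $\kappa$, since under $(\star)$ a forced trader has only internal segments. Except in Section 4, **we assume from now on that the graph is strongly connected.**

**Lemma 3.**

(i) Let $p>0$, $\zeta\in Z_i$ and $\beta_i\ge0$. Define the *violation* of $\zeta$ as
$$\sum_{e\in E_i:\ p_j>u_e\beta_i}\zeta_e+\sum_{e\in E_i:\ p_j<u_e\beta_i}(B_e-\zeta_e).$$
There is an optimal $z_i$ with $\|z_i-\zeta\|_1$ at most twice the violation.

(ii) Given $p>0$ and $\gamma\ge0$, a state at $p$ with $s\le\gamma$ can be found, if one exists, in $O(mn^2+m\log m)$ operations.

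(iii) If a sequence of states has prices tending to $d\ne0$ and surpluses tending to 0, then $d>0$ and $d$ is an equilibrium price vector.

*Proof.* (i) Empty the segments in the first sum and fill those in the second. The total share now differs from 1 by at most the violation. Restore it by filling cheapest non-full segments or emptying most expensive used ones.

(ii) Obtain each $\beta_i$ from a greedy optimal share vector. By complementary slackness, every optimal $z_i$ satisfies (O) with this $\beta_i$. This fixes $z_e$ unless the cost of $e$ equals $\beta_i$. Choosing the remaining amounts $p_iz_e$ is a feasible flow problem with $O(n)$ nodes and $O(m)$ arcs.

(iii) Pass to a subsequence on which the shares converge to $z$. Then $(d,z)$ has zero surplus, and no used segment costs more than a non-full segment of the same trader. If $d$ has a zero entry, strong connectivity gives a segment $e=(i,j)$ with $d_i>0=d_j$. Zero surplus forces $z_e=0$, and it forces every used segment of $i$ to have positive cost. But $e$ is non-full and has cost zero, a contradiction. ∎

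The next lemma extends the level-set argument of [11].

**Lemma 4 (comparison).** Let $(p,z,\beta)$ and $(p',z',\beta')$ be states with surpluses $s$ and $s'$. Put $x_j=p_j/p'_j$ and $b_i=\beta_i/\beta'_i$. For $t>0$, let $D(t)$ be the maximum of $ts'(T)-s(T)$ over the two sets $T=\{x<t\}$ and $T=\{x\le t\}$.

(a) Every $e=(i,j)$ satisfies $p'_iz'_e|x_i-x_j|\le D(x_j)$.

(b) Every $e=(i,j)$ with $x_j\ne b_i$ satisfies $p_i|z_e-z'_e|\le D(x_j)$.

(c) Let $0<\gamma\le\gamma'$. Suppose $s'\le\gamma'$, and $s_j\ge\gamma$ whenever $p_j<p'_j$. Then $p\ge(\gamma/\gamma')p'$.

*Proof.* If $z_e<z'_e$, then (O) gives $p_j\ge u_e\beta_i$ and $p'_j\le u_e\beta'_i$, so $x_j\ge b_i$. Together with the symmetric statement, this gives
$$x_j<b_i\Rightarrow z_e\ge z'_e,\qquad x_j>b_i\Rightarrow z_e\le z'_e. \tag{1}$$
Let $T$ be either level set. For each $i$, either $x<b_i$ throughout $T$ or $x>b_i$ throughout its complement. Since shares sum to 1, both cases give $z_i(T)\ge z'_i(T)$.

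From $s(T)=\sum_ip_i(\mathbf 1_T(i)-z_i(T))$ we obtain
$$ts'(T)-s(T)=\sum_ip_i\big(z_i(T)-z'_i(T)\big)+\sum_{\substack{e=(i,j)\text{ with exactly}\\ \text{one end in }T}}p'_iz'_e\,|x_i-t|. \tag{2}$$
Every term on the right is nonnegative.

For (a), assume $x_i\ne x_j$, and take $t=x_j$ and the level set separating $i$ from $j$.

For (b), again take $t=x_j$. If $x_j<b_i$, use $T=\{x\le t\}$ and apply (1) to the segments of $i$ into $T$. If $x_j>b_i$, use $T=\{x<t\}$ and apply (1) to her segments into the complement. In both cases $z_i(T)-z'_i(T)\ge|z_e-z'_e|$.

For (c), suppose $t=\min_jx_j<1$, and take $T=\{x\le t\}$. By (2), $\gamma|T|\le s(T)\le ts'(T)\le t\gamma'|T|$. ∎

## 3. A descending-price procedure

**Proposition 5.** Let $H\ge100m$ and $1\le\theta\le H$ be integers. Given a state $(q,z^0,\beta^0)$ with all surpluses at most $H$, a procedure Descend finds a state $(p,z,\beta)$ such that:

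1. $p\le q$, and $p_j=q_j$ for some $j$;
2. $s\le\theta+\frac12$;
3. $s_j\ge\theta-\frac12$ whenever $p_j<q_j$.

It uses $O(mn^2\log^2H)$ operations. For rational input, all numbers have size polynomial in the size of that input.

Descend repeats a *sweep* followed by a *rounding* until $s\le\theta+\frac12$. The rounding serves only to control the sizes of numbers.

### 3.1 The sweep

Let the sweep start with prices $p^\circ$, shares $z^\circ$ and surpluses $s^\circ$. Number the goods so that $s^\circ_1\ge\dots\ge s^\circ_n$, and put
$$h_v=\max(s_v^\circ-\theta,0),\qquad g_k=h_k-h_{k+1},\qquad S_k=\{1,\dots,k\}.$$
Since $h_n=0$, we have $\sum_{k<n}g_k=h_1$. Call $p_i^\circ z_e$ the *nominal flow* on $e=(i,j)$. Let $O_k$ be the nominal flow leaving $S_k$ at the start of the sweep. The surplus of a set equals its outflow minus its inflow, so
$$O_k\ge s^\circ(S_k)\ge h_1\quad\text{whenever }g_k>0. \tag{3}$$

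For each $k$ with $g_k>0$, in increasing order, *step $k$* runs the following continuous process.

- **Shift.** Suppose a trader has a used segment with head outside $S_k$ and a non-full segment of equal cost with head in $S_k$. Move share from the former to the latter.
- **Lower.** If there is no such pair, decrease the prices in $S_k$ by a common factor, keeping all shares fixed.

The step ends as soon as the factor applied in this step reaches $1-g_k/(8O_k)$, or the nominal flow shifted in this step reaches $g_k/8$. Both operations keep the shares optimal.

**Lemma 6.** Goods with $h_v>0$ end the sweep with surplus at least $\theta$. The other goods keep their prices, and their surpluses do not decrease. The maximum surplus does not increase. The vector $h'=\max(s-\theta,0)$ at the end of the sweep satisfies
$$\|h'\|_2^2\le\Big(1-\frac1{11n^2}\Big)\|h\|_2^2 .$$

*Proof.* By (3), prices stay between $\frac78p^\circ$ and $p^\circ$. The total nominal flow shifted is at most $h_1/8$. So, when $g_k>0$, the nominal flow leaving $S_k$ stays between $\frac78O_k$ and $\frac98O_k$.

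In step $k$, shifting nominal flow $a$ reduces $s(S_k)$ by an amount between $\frac78a$ and $a$. Decreasing the step's factor by $a$ reduces $s(S_k)$ by an amount between $\frac{49}{64}O_ka$ and $\frac98O_ka$. Hence the total reduction $\tau_k$ in step $k$ satisfies
$$g_k/11\le\tau_k\le g_k/2. \tag{4}$$

During step $k$, surpluses outside $S_k$ do not decrease, and shifts do not increase surpluses in $S_k$. Multiplying the prices in $S_k$ by $1-\varepsilon$ changes $s_v$, for $v\in S_k$, by
$$-\varepsilon\,\big(s_v+\text{money paid for }v\text{ by traders outside }S_k\big).$$
Thus, as long as the surpluses in $S_k$ are positive, none of them increases. Up to the first time positivity could fail, a good $v$ with $h_v>0$ has lost at most $\sum_{k\ge v}g_k/2=h_v/2$. Its surplus is therefore still at least $\theta$, and positivity never fails. This proves the first two claims.

Let $\ell_{kv}\ge0$ be the loss of good $v\le k$ in step $k$, and let $a_{kv}\ge0$ be the gain of good $v>k$. For fixed $k$, the losses and the gains each sum to $\tau_k$; skipped steps contribute zero. Put $L_v=\sum_k\ell_{kv}$ and $A_v=\sum_ka_{kv}$. By (4), $L_v\le h_v/2$ and $A_v\le(h_1-h_v)/2$. Therefore
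$$0\le h'_v\le h_v+A_v-L_v\le h_1,$$
which proves the third claim.

Let $\mu_k=(h_k+h_{k+1})/2$ and $W=\sum_vh_v(L_v-A_v)$. Then
$$W=\sum_k\Big[\sum_{v\le k}\ell_{kv}(h_v-\mu_k)+\sum_{v>k}a_{kv}(\mu_k-h_v)\Big]\ \ge\ \sum_k\tau_kg_k .$$
Using $\ell_{kv},a_{kv}\le g_k/2$, we get
$$L_v^2=\sum_{k\ge v}\ell_{kv}\Big(\ell_{kv}+2\sum_{v\le k'<k}\ell_{k'v}\Big)\le\sum_{k\ge v}\ell_{kv}(h_v-\mu_k),$$
$$A_v^2=\sum_{k<v}a_{kv}\Big(a_{kv}+2\sum_{k<k'<v}a_{k'v}\Big)\le\sum_{k<v}a_{kv}(\mu_k-h_v).$$
Consequently
$$\|h'\|_2^2\le\|h\|_2^2-2W+\sum_v(L_v^2+A_v^2)\le\|h\|_2^2-W.$$
Finally, $W\ge\sum_kg_k^2/11\ge h_1^2/(11n)\ge\|h\|_2^2/(11n^2)$. ∎

**Implementation.** Let $X$ be the product of all factors applied so far in the sweep. For $j\in S_k$, store $\bar p_j=p_j/X$, which stays constant once $j$ has joined the set. Each trader keeps two heaps:

- a min-heap of her non-full segments into $S_k$, with keys $\bar p_j/u_e$;
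- a max-heap of her used segments into the complement, with keys $p_j^\circ/u_e$.

If both are nonempty, she can shift when $X$ equals the second top key divided by the first. A global heap of these ratios gives the next event.

Each maximal shift ends a step, empties a segment, or fills a segment. The sets $S_k$ are nested, so a segment only loses share before its head joins and only gains share afterwards. It is thus emptied at most once and filled at most once. The values $O_k$ can be computed incrementally. A sweep therefore takes $O(m\log m)$ operations.

### 3.2 Rounding and proof of Proposition 5

Let $\epsilon=H^{-4}$ and $R=\lceil44n^2\ln(2\sqrt nH)\rceil\le H^3$. We maintain the following after $r\le R$ roundings:
$$p\le q,\qquad s\le H+r\epsilon,\qquad p_j<q_j\Rightarrow s_j\ge\theta-r\epsilon. \tag{5}$$
Sweeps preserve (5), by Lemma 6. Since some surplus is nonpositive, (5) implies that $p_j=q_j$ for some $j$.

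Consider the state after one of the first $R$ sweeps. Put $x_j=p_j/q_j$, and $w_e=1+q_iz_e^0$ for $e=(i,j)$. We claim that
$$\frac1{2H}\le x_j\le1,\qquad w_e|x_i-x_j|\le H^2,\qquad p_iz_e\le H^5w_e. \tag{6}$$
Apply Lemma 4 with the input state as the primed state. Part (c) gives the first bound for any state satisfying (5). Part (a) gives the second, since $D(t)\le3nH\le H^2-1$ for $t\le1$. Each sweep shifts nominal flow at most $H/8$, so by the first bound it increases $q_iz_e$ by at most $H^2/4$. As $R\le H^3$, the third bound follows.

Let $M=H^{11}$. For each segment $e$ and each ordering $(i,j)$ of its ends, let $\gamma^e_{ij}$ be the least number of the form $1+l/(Mw_e)$, with $l\in\mathbb Z$, that is at least $x_i/x_j$. By (6), $|l|\le2H^3M+1$, so binary search finds it in $O(\log H)$ operations.

The **rounding** keeps $z$ and replaces $(p,\beta)$ by the greatest solution $(p',\beta')$ of
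$$p'\le q,\qquad p'_i/q_i\le\gamma^e_{ij}\,p'_j/q_j,\qquad\text{and (O) for the current }z .$$
A trader with no non-full segment imposes no condition on prices. We omit her threshold from this system and recompute it afterwards.

This is a shortest path problem with multiplicative lengths. The current $(p,\beta)$ is feasible and so serves as a potential. Dijkstra's algorithm therefore solves the problem in $O(m\log m)$ operations.

Put $\xi_j=p'_j/p_j\ge1$. Some $\xi_j$ equals 1, and the ends of each segment satisfy $\xi_i/\xi_j\le1+2H/(Mw_e)$ in both orders. By connectivity, $\xi\le1+4nH/M\le2$. Hence $|\xi_i-\xi_j|\le4H/(Mw_e)$. The new surplus is
$$s'_j=\xi_js_j+\sum_{e=(i,j)}p_iz_e(\xi_j-\xi_i).$$
By (6) and $|s_j|\le H^2$,
$$|s'_j-s_j|\le(4nH^3+4mH^6)/M\le\epsilon .$$
Since $p\le p'\le q$, (5) now holds with $r+1$.

While Descend runs, $\|h\|_2>\frac12$. A sweep and a rounding bring this norm to at most
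$$\Big(1-\frac1{22n^2}\Big)\|h\|_2+\sqrt n\,\epsilon\le\Big(1-\frac1{44n^2}\Big)\|h\|_2 .$$
Initially $\|h\|_2\le\sqrt nH$, so Descend stops within $R$ rounds. Properties 1–3 follow from the stopping rule and (5). Each round costs $O(m\log H)$ operations.

**Sizes of numbers.** After a rounding, each price is some $q_j$ times the product of the coefficients along a simple path. These coefficients are built from $q$, $u$, $z^0$ and integers of absolute value $H^{O(1)}$. So the prices at the start of every sweep have size bounded by one fixed polynomial in the input size.

Within a sweep, each computed value of $X$ is its value at an earlier step boundary times one factor. That factor is either $1-g_k/(8O_k)$ or a ratio of two segment costs at $p^\circ$. Thus $X$ is a product of at most $n$ such factors.

The nominal flows are integer combinations of the numbers $p_i^\circ z_e^\circ$, $p_i^\circ B_e$ and $g_k/8$. Let $\Lambda$ be a common denominator of $z^\circ$ and $B$, and let $\Pi$ be the product of all numerators and denominators of $p^\circ$. Then $8\Lambda\Pi$ is a common denominator of the shares throughout the sweep. The size of the shares therefore grows only by an additive polynomial per round, and all sizes remain polynomial. ∎

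## 4. Proof of Theorem 1

**Existence.** In a strongly connected market, run Descend with $\theta=1$ from $q=(H,\dots,H)$ and any optimal shares. Dividing the output prices by $H$ gives a state with maximum price 1 and $s\le3/(2H)$. Surpluses sum to zero, so they tend to 0 as $H\to\infty$. Lemma 3(iii), applied to a convergent subsequence, gives an equilibrium. By the reduction in Section 2, $(\star)$ implies existence in general.

An equilibrium scaled so that $p\ge1$ is feasible for (CP). Any feasible $y$ is a circulation, so it vanishes between strongly connected components. The caps then imply $(\star)$. This proves both equivalences.

**Convexity and optimality.** The function $p_i\log(p_i/p_j)$ is convex. Hence $G_i$ is a maximum of convex functions, and (CP) is a convex program.

Let $(p,y)$ be feasible and put $z_e=y_e/p_i$. Since $y$ is a circulation, $\sum_{e=(i,j)}y_e\log(p_i/p_j)=0$. The objective therefore equals
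$$\sum_i\Big[G_i(p)-\sum_{e=(i,j)\in E_i}z_e\,p_i\log\frac{u_ep_i}{p_j}\Big].$$
Each bracket is nonnegative. The coefficient of $z_e$ is a strictly decreasing function of the cost of $e$, so the bracket vanishes exactly when $z_i$ is optimal. Since an equilibrium exists, the value of (CP) is 0, and its optimal solutions are exactly the equilibria with $p\ge1$.

**Polyhedrality.** Declare each segment empty, partial or full, and add the following linear constraints to those of (CP):

- $y_e=0$ on empty segments, and $y_e=B_ep_i$ on full ones;
- no non-empty segment costs more than a non-full segment of the same trader.

The optimal set is the union of the finitely many pointed polyhedra obtained in this way. It is closed and convex, so it is the polyhedron generated by their vertices and rays. Each of its vertices is a vertex of one of the pieces. For rational data, such a vertex is rational and of polynomial size. ∎

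## 5. Labels and a two-variable polyhedron

The main algorithm maintains two sets of labelled segments, $U$ ("used") and $N$ ("non-full"). They impose the constraints
$$p_j\le u_e\beta_i\ \ \text{for }e=(i,j)\in U,\qquad p_j\ge u_e\beta_i\ \ \text{for }e=(i,j)\in N. \tag{F}$$
Throughout this section, assume that some equilibrium state $(p^*,z^*,\beta^*)$ satisfies (F).

Let $\Gamma$ be the graph on the $2n$ variables $\beta_i,p_j$ that has an edge $\beta_ip_j$ for each $(i,j)\in U\cap N$. Its components partition the goods into *blocks*. Within a component, (F) fixes all ratios. So every nonnegative solution of (F) has $p_j=\alpha_jP_a$ for each good $j$ in block $a$, where $P_a=\sum_{j\in a}p_j$. The constants $\alpha_j>0$ are computed along a spanning forest of $\Gamma$.

For $z_i\in Z_i$, define
$$v_i(z_i)=\sum_{e\in E_i\setminus U}z_e+\sum_{e\in E_i\setminus N}(B_e-z_e).$$
Find a minimizer $\tilde z_i\in Z_i$ greedily, and put $\eta_i=v_i(\tilde z_i)$. On the blocks, define
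$$Q_{ab}=\sum_{i\in a}\alpha_i\tilde z_i(b),\qquad \sigma(P)=P-Q^{\mathsf T}P .$$
The matrix $Q$ is stochastic and has at most $m$ nonzero entries. The number $\sigma_a(P)$ is the total surplus of block $a$ under the shares $\tilde z$.

**Lemma 7.** In $O(n^3)$ operations one can construct a system $\mathcal M$ of $O(m)$ inequalities in $P$, each with right-hand side 1, at most one positive coefficient and at most one negative coefficient, such that for all $P\ge0$:
$$\|\sigma(P)\|_1\le1\ \Longrightarrow\ P\text{ satisfies }\mathcal M\ \Longrightarrow\ \|\sigma(P)\|_1\le2m .$$

*Proof.* View $Q$ as a Markov chain, with transient set $I$ and recurrent set $J$. On each recurrent class, let $\pi$ be its stationary distribution. On $I$, let $\pi$ be the unique solution of $\pi_a=1+\sum_{b\in I}\pi_bQ_{ba}$. Then $\pi>0$, and Gaussian elimination computes it.

Add a node 0 and define a flow $\varphi$ by
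$$\varphi_{ab}=\pi_aQ_{ab}\ \ (a,b\in I\text{ or }a,b\in J),\qquad \varphi_{0a}=1,\quad\varphi_{a0}=\pi_a\sum_{b\in J}Q_{ab}\ \ (a\in I).$$
Flow is conserved at every block, and hence also at 0. So $\varphi$ is a circulation, supported on at most $m+n\le2m$ arcs. Put $Y_a=P_a/\pi_a$ and $Y_0=0$. Let $\mathcal M$ consist of the inequalities
$$\pm\,\varphi_{ab}(Y_a-Y_b)\le1\quad\text{for all arcs }ab .$$

Let $\rho_a=\sum_b\varphi_{ba}(Y_a-Y_b)$. This is the net outflow at $a$ of the flow $(\varphi_{ab}Y_a)$, so $\rho$ sums to zero. For $a\in J$, put $\lambda_a=\sum_{b\in I}P_bQ_{ba}\ge0$. Then $\rho=\sigma$ on $I$, $\rho=\sigma+\lambda$ on $J$, and
$$-\rho_0=\sum_{a\in J}\lambda_a=\sigma(I)\le\|\sigma\|_1/2.$$
It follows that $\|\sigma\|_1\le\|\rho\|_1\le2\|\sigma\|_1$. If $\mathcal M$ holds, then $\|\rho\|_1\le2m$. This proves the second implication.

For the first implication, take an arc $ab$ with $Y_a\ne Y_b$ and put $t=Y_b$. Let $T$ be whichever of $\{Y>t\}$ and $\{Y\ge t\}$ separates $a$ from $b$. Since $\varphi$ is a circulation,
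$$\rho(T)=\sum_{a'b'\text{ entering or leaving }T}\varphi_{a'b'}|Y_{a'}-t|\ \ge\ \varphi_{ab}|Y_a-Y_b| .$$
On the other hand, $\rho(T)\le\|\rho\|_1/2\le\|\sigma\|_1$. ∎

Define
$$\mathcal P=\{(p,\beta)\ge0:\ \text{(F) holds},\ \ \eta_ip_i\le1\text{ for all }i,\ \ P\text{ satisfies }\mathcal M\},$$
where $P_a$ stands for $p_j/\alpha_j$ for a fixed $j\in a$. If trader $i$ has no segment in $N$, we omit $\beta_i$ and its constraints, since any large $\beta_i$ satisfies them. Every remaining threshold is bounded by a multiple of a price.

The inequalities of $\mathcal P$ have the form required in Fact A. A small multiple of $(p^*,\beta^*)$ is a positive point of $\mathcal P$.

Put $\Delta=4m^2$ and $K=18m\Delta$. Call a state *balanced* if $|s(T)|\le\Delta$ for all $T$. Call it *quiet* if it is balanced, satisfies (F), and has
$$p_iz_e\le2\Delta\ \text{ for all }e=(i,j)\notin U,\qquad p_i(B_e-z_e)\le2\Delta\ \text{ for all }e=(i,j)\notin N .$$

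**Lemma 8.** If $(p,z,\beta)$ is quiet, then $(p,\beta)/K\in\mathcal P$.

*Proof.* We have $\sum_ip_iv_i(z_i)\le4m\Delta$, so $\eta_ip_i\le K$. Moreover,
$$\sum_{e\in E_i\setminus(U\cap N)}|z_e-\tilde z_e|\le v_i(z_i)+v_i(\tilde z_i)\le2v_i(z_i).$$
The segments in $E_i\cap U\cap N$ all lead to one block, and both share vectors sum to 1. Hence $\sum_a|z_i(a)-\tilde z_i(a)|\le4v_i(z_i)$. Therefore
$$\|\sigma(P)\|_1\le\|s\|_1+4\sum_ip_iv_i(z_i)\le2\Delta+16m\Delta\le K .$$
By Lemma 7, $P/K$ satisfies $\mathcal M$. ∎

The system $\mathcal P$ controls only the total surplus of each block. The next lemma shows that this suffices to control every good.

**Lemma 9.** If $(p,\beta)\in\mathcal P$ and $p>0$, then there is a state at $p$ with $\|s\|_\infty\le9m^2$.

*Proof.* Give the omitted thresholds large values. By (F), the violation of $\tilde z_i$ at $(p,\beta_i)$ is at most $\eta_i$. Lemma 3(i) gives a state $(p,z,\hat\beta)$ with $p_i\|z_i-\tilde z_i\|_1\le2$ for all $i$. By Lemma 7, every union $T$ of blocks satisfies
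$$|s(T)|\le\|\sigma(P)\|_1/2+2n\le3m .$$

Apply Lemma 4 to this state, with the equilibrium as the primed state. Both $p$ and $p^*$ come from solutions of (F), so $x_j=p_j/p_j^*$ is constant on blocks. The level sets are therefore unions of blocks, and $D(t)\le3m$ for all $t$.

Now consider the shares $z^*$ at the prices $p$. The surplus of good $j$ is
$$\sum_{e=(i,j)}p_i^*z_e^*(x_j-x_i),$$
which has absolute value at most $3m^2$ by Lemma 4(a).

These shares are also nearly optimal at $p$. If $p_j>u_e\hat\beta_i$ and $z_e^*>0$, then $z_e=0$ and $x_j>\hat\beta_i/\beta^*_i$. Lemma 4(b) then gives $p_iz_e^*\le3m$. Likewise, if $p_j<u_e\hat\beta_i$ and $z_e^*<B_e$, then $z_e=B_e$ and $x_j<\hat\beta_i/\beta_i^*$, so $p_i(B_e-z_e^*)\le3m$.

Thus the violations of the $z_i^*$ at $(p,\hat\beta)$, weighted by $p_i$, sum to at most $3m^2$. Making these shares optimal by Lemma 3(i) changes each surplus by at most $6m^2$. ∎

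**Lemma 10.** In $O(mn^2\log m)$ operations, one can find either an equilibrium or the greatest point of $\mathcal P$. In the latter case, its prices are positive.

*Proof.* The recession cone of $\mathcal P$ consists of the nonnegative vectors $\omega$ satisfying $O(m)$ constraints of the forms $\omega_a\le\gamma\omega_b$ and $\omega_a\le0$. View a constraint of the first form as an arc $ab$ with multiplier $\gamma$. A variable must vanish if it can reach a constraint of the second form or a cycle with product less than 1. The remaining variables have a positive solution, given by shortest paths. Bellman–Ford, run first in each strongly connected component and then on the remaining variables, thus finds a nonzero recession direction in $O(mn)$ operations if one exists.

If there is none, then $\mathcal P$ is bounded and Fact A applies. The greatest point is positive because $\mathcal P$ contains a positive point.

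Otherwise, the direction has a nonzero price part $d$. For a small $\varepsilon>0$ and every $\lambda>0$, Lemma 9 gives a state at $\varepsilon p^*+\lambda d$ with $\|s\|_\infty\le9m^2$. Divide by $\lambda$ and let $\lambda\to\infty$. By Lemma 3(iii), $d$ is an equilibrium price vector. Lemma 3(ii) with $\gamma=0$ finds the shares. ∎

## 6. The algorithm and proof of Theorem 2

Check $(\star)$ and reduce to the strongly connected case. Initially, $N$ consists of the segments with cap 2, and $U$ consists of the segments of forced traders. These sets are disjoint, and exactly $\kappa$ segments are unlabelled. Put $H=18Km^2$.

**Phase $k=1,2,\dots$**

1. Construct $\mathcal P$ and apply Lemma 10. If it returns an equilibrium, stop. Otherwise, let $\hat p$ be the prices of the greatest point.
2. Put $q=2K\hat p$. By Lemmas 9 and 3(ii), find a state at $q$ with $s\le H$.
3. Run Descend from this state with $\theta=k$, obtaining $(p^k,z^k,\beta^k)$.
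4. Add each $e=(i,j)$ with $p_i^kz_e^k>2\Delta$ to $U$. Add each $e=(i,j)$ with $p_i^k(B_e-z_e^k)>2\Delta$ to $N$.
5. Consider each $e=(i,j)$ for which $\beta_i$ and $p_j$ lie in the same component of $\Gamma$. The equations in (F) fix the ratio $p_j/(u_e\beta_i)$. Add $e$ to $U$ if this ratio is at most 1, and to $N$ if it is at least 1.

Step 5 changes neither the solutions of (F) nor the components of $\Gamma$.

Put $p^0=0$. We prove the following statements by induction over the completed phases.

- **(I$_k$)** After phase $k$, every balanced state with $p\ge p^k$ satisfies (F).
- **(II$_k$)** After phase $k\ge1$, the state $(p^k,z^k,\beta^k)$ is quiet.
- **(III$_k$)** Phase $k\ge1$ labels a previously unlabelled segment or merges two components of $\Gamma$.

Statement (I$_0$) holds because a segment with cap 2 is never full, and a segment of a forced trader is always used.

Consider phase $k$. By (III) for the earlier phases, $k\le\kappa+2n\le3m$. An equilibrium exists by Theorem 1. Scaled up sufficiently, it satisfies (F) by (I$_{k-1}$). Hence Section 5 applies, and Steps 1–3 are well defined. Suppose the algorithm does not stop in Step 1. The new state has $s\le k+\frac12\le4m$, so it is balanced.

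**Prices increase from phase to phase.** Let $k\ge2$. By (II$_{k-1}$) and Lemma 8,
$$p^{k-1}\le K\hat p\le q.$$
A good with $p_j^k<p_j^{k-1}$ therefore has $p_j^k<q_j$, so its new surplus is at least $k-\frac12$. All surpluses of the previous state are at most $k-\frac12$. Lemma 4(c) gives $p^k\ge p^{k-1}$. This inequality is trivial for $k=1$. By (I$_{k-1}$), the new state satisfies (F) for the old labels.

**Proof of (III$_k$).** Some good has $p_j^k=q_j=2K\hat p_j>K\hat p_j$. By Lemma 8, the new state is not quiet for the old labels. It is balanced and satisfies (F), so Step 4 gives a new label to some segment $e=(i,j)$.

The variables $\beta_i$ and $p_j$ were in different components of $\Gamma$. For $k=1$ this holds because $\Gamma$ had no edges. For $k\ge2$, suppose they were in the same component. Then $p^k_j/(u_e\beta_i^k)$ is the fixed ratio from Step 5. By (O), it is at most 1 if $z_e^k>0$ and at least 1 if $z^k_e<B_e$. Step 5 of the previous phase would already have assigned the label, a contradiction.

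So either $e$ was unlabelled, or it now lies in $U\cap N$ and merges two components.

**Proof of (I$_k$) and (II$_k$).** Let $(p',z',\beta')$ be balanced with $p'\ge p^k$. It satisfies the old constraints, since $p'\ge p^{k-1}$. Apply Lemma 4 with $(p^k,z^k,\beta^k)$ as the unprimed state. Then $x\le1$, so $D(x_j)\le2\Delta$ for every $j$.

Suppose Step 4 adds $e=(i,j)$ to $U$, but $p'_j>u_e\beta'_i$. Then $z'_e=0$. Since $p_j^k\le u_e\beta_i^k$, we also have $x_j<b_i$. Lemma 4(b) gives $p_i^kz_e^k\le2\Delta$, a contradiction.

Suppose Step 4 adds $e$ to $N$, but $p'_j<u_e\beta_i'$. Then $z'_e=B_e$ and $x_j>b_i$. Lemma 4(b) gives $p_i^k(B_e-z_e^k)\le2\Delta$, again a contradiction.

This proves (I$_k$). In particular, the state $(p^k,z^k,\beta^k)$ satisfies the updated (F). By Step 4 it is quiet, which proves (II$_k$).

**Complexity.** By (III), the algorithm stops within $\kappa+2n$ phases, and it stops only with an equilibrium. Steps 1 and 2 cost $O(mn^2\log m)$ operations. Since $H=O(m^5)$, Step 3 costs $O(mn^2\log^2m)$. Steps 4 and 5 cost $O(m)$. The total is $O((n+\kappa)mn^2\log^2m)$.

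Only the sets $U$ and $N$ and the counter $k$ are passed from one phase to the next. The coefficients of $\mathcal P$ are computed from these sets and the input by path products, greedy choices and Gaussian elimination. They therefore have size bounded by a fixed polynomial in the input size, and so do $q$ and the state found in Step 2. By Proposition 5, the same holds for all numbers in Step 3. The algorithm is strongly polynomial. ∎
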